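\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\nabla_{\!\varepsilon}}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Failure of global Schauder estimates]{Failure of global Schauder estimates\\ for systems of $p$-Laplace type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions to elliptic systems with Uhlenbeck structure have a H\"older continuous gradient in the interior, and up to a smooth boundary on which they vanish. It has been an open problem whether this remains true for general smooth Dirichlet data. We show that it does not. For every $p\in(1,\infty)$, and in all sufficiently high dimensions, there is such a system, equal to the $p$-Laplace system for small and for large gradients, with a one-homogeneous Lipschitz solution in a half-space that is not linear but has linear boundary values. We also obtain a smooth, uniformly elliptic system with Uhlenbeck structure, a smooth convex domain and a smooth boundary datum for which the gradient of the solution is not in VMO.
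\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Dirichlet problem
\begin{equation}\label{sys}
\begin{cases}
-\dv\big(a(|\nabla u|)\nabla u\big)=0&\text{in }\Omega\\
u=g&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is a smooth domain, $u:\Omega\to\R^N$, and $g$ is smooth. The function $sa(s)$ vanishes at $0$, and its derivative is comparable to $s^{p-2}$ for some $p\in(1,\infty)$. Such systems are said to be of $p$-Laplace type, or to have Uhlenbeck structure. Their solutions minimize a strictly convex functional of the form $\int F(|\nabla u|)$.

We prove that $\nabla u$ can be discontinuous at $\partial\Omega$. This happens even if the system is smooth and uniformly elliptic, the boundary is flat, and $g$ is linear. Thus the structure condition that excludes interior singularities does not exclude boundary singularities.

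Minimizers of general uniformly convex vectorial functionals may be singular in the interior \cite{Ne,SY}. By contrast, Uhlenbeck \cite{Uh} showed that the radial structure forces interior $C^{1,\alpha}$ regularity. For $N=1$ this extends to the boundary for arbitrary smooth data \cite{Li}. For systems the extension is known when $g=0$, where an odd reflection is available; see Chen and DiBenedetto \cite{CD} and Hamburger \cite{Ha}. Still for $g=0$, Breit, Cianchi, Diening and Schwarzacher \cite{BCDS} developed a sharp global theory for the $p$-Laplace system in H\"older, Campanato, BMO and VMO spaces. Their paper is the starting point of ours.

For $g\ne0$, solutions are Lipschitz continuous up to the boundary by a theorem of Foss \cite{Fo}. The theory of general nondegenerate systems gives a criterion for a boundary point to be regular \cite{Gr}, and shows that almost every boundary point is regular \cite{DKM,KM}. Global $C^{1,\alpha}$ regularity for \eqref{sys} is recorded as an open problem in the introductions of \cite{BDLS} and \cite{St}. It is closely tied to a Liouville property in the half-space, see \cite{GNJS}. Giaquinta's example of a boundary singularity \cite{Gi} concerns a quasilinear system that is not of the form \eqref{sys}.

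\section{Main results}

Our main theorem disproves the Liouville property just mentioned.

\begin{theorem}\label{main}{\rm\bf[Singular solutions in a half-space]}
There exists $n_0$ with the following property. Let $n,N\ge n_0$ and $p\in(1,\infty)$. Then there exist $a\in C^\infty(0,\infty)$, with
\[
(sa(s))'>0\ \text{ for all }s>0,\qquad a(s)=s^{p-2}\ \text{ outside a compact subset of }(0,\infty),
\]
and a Lipschitz weak solution $u:\R^n_+\to\R^N$ to $\dv(a(|\nabla u|)\nabla u)=0$, such that $u$ is positively homogeneous of degree one, $u$ is linear on $\partial\R^n_+$, and $u$ is not linear.
\end{theorem}

The gradient of this solution has the same positive mean oscillation on all half-balls centered at the origin. The next result is a global version.

\begin{theorem}\label{global}{\rm\bf[Failure of global gradient regularity]}
There exist $n$ and $N$, a function $a\in C^\infty[0,\infty)$, constant near $0$ and near $\infty$ and such that $(sa(s))'>0$, a smooth bounded convex domain $\Omega\subset\R^n$, and $g\in C^\infty(\partial\Omega;\R^N)$, for which the unique weak solution to \eqref{sys} satisfies $\nabla u\notin{\rm VMO}(\Omega)$. In particular, $u\notin C^1(\overline\Omega)$.
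\end{theorem}

\begin{remark}
Within the class \eqref{sys}, the Lipschitz regularity of \cite{Fo} therefore cannot be improved to $C^1$, and the H\"older and VMO conclusions of \cite{BCDS} have no counterpart for non-zero data. Our solutions are also stationary counterexamples for the corresponding parabolic systems.
\end{remark}

\begin{remark}
We do not settle the pure power case $a(s)\equiv s^{p-2}$. Theorem \ref{main} shows that a proof of boundary regularity in that case would have to use more than the structure and growth conditions. The number $n_0$ is large, and we have not tried to optimize it.
\end{remark}

Let us describe the construction. Since $|\nabla u|^2$ satisfies a scalar diffusion equation, it helps to think of it as a temperature. Our solution is nearly linear outside a cone of aperture $\eps$ around a subspace of codimension five that is orthogonal to the boundary. Inside the cone, $|\nabla u|$ is slightly smaller and $a(|\nabla u|)$ is much smaller. The function $a$ is so steep in this range that very little heat reaches the axis of the cone. For the cone to persist at all scales, two balances must hold, and the boundary provides both. First, a boundary layer at the foot of the cone absorbs the heat reaching the axis; this fixes $\eps$. Second, the boundary replaces the heat lost by the surrounding region; this fixes the slope of $a$ outside the cone.

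The proof is a Lyapunov--Schmidt reduction, carried out in the energy space by means of the Leray--Schauder degree. It requires no pointwise estimate for the unknown solution.

\section{A system with constant coefficients}\label{sec:outer}

From now on $M\ge40$ is a large integer and $n=M+5$. Points of $\R^n_+$ are written $(x,y,z)\in\R^{M-1}\times\R^5\times(0,\infty)$, and $S$ is the unit half-sphere in $\R^n_+$. A map $v=(v',v^M)$ with values in $\R^{M-1}\times\R$ is \emph{equivariant} if $v(Ox,O'y,z)=(Ov',v^M)(x,y,z)$ for all orthogonal matrices $O,O'$. We denote by $\V_j$ the space of equivariant maps that are homogeneous of degree $j$ and belong to $W^{1,2}_0(S)$. The symbol $\nabla$ denotes the full gradient.

Let $\mathbf T\in L^2(S)$ be a $0$-homogeneous matrix field with the symmetries of the gradient of an equivariant map. Then
\begin{equation}\label{weak}
\int_S\mathbf T\cdot\nabla\zeta=0\quad\text{for all }\zeta\in\V_{1-n}
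\qquad\Longrightarrow\qquad \dv\mathbf T=0\ \text{ in }\R^n_+.
\end{equation}
Indeed, given a test function $v$, average it over the symmetry group and take $\zeta=\int_0^\infty\rho^{n-2}v(\rho\,\cdot)\,d\rho$.

For $q\ge1$, let $P$ be the matrix of the map $(x,y,z)\mapsto(x,qz)$, and set
\[
X=(x,Z)=(x,z/q),\qquad r=|X|,\qquad \Sigma=\{X\in\R^M:r=1,\ Z>0\}.
\]
Thus $P\cdot\nabla v=\dv_Xv$. For $\tau\in[0,\frac1{20}]$ let $\mathbb A=I-\tau|P|^{-2}P\otimes P$. Fix a smooth invariant function $\eta\ge0$, $\eta\not\equiv0$, with compact support in $S\cap\{y\ne0\}$.

\begin{proposition}\label{outer}
Let $q$ be sufficiently large. The two null spaces of the form $\int_S\mathbb A\nabla\varphi\cdot\nabla\zeta$ on $\V_1\times\V_{1-n}$ are spanned by $ze_M$ and by a map $\Xi_\tau$, smooth on $\overline S$, with $\int_S\eta\,\Xi_\tau^M>0$. The function $J(\tau)=\int_\Sigma\dv_X\Xi_\tau|_{y=0}$ satisfies $J(0)<0<J(\frac1{20})$.
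\end{proposition}

\begin{proof}
An element of the first null space solves a strongly elliptic system with constant coefficients and zero boundary values. It is therefore smooth at the origin, hence linear, hence a multiple of $ze_M$. By G\aa rding's inequality the index is zero, so the second null space is a line as well. All this also holds for $q=\infty$, and the line depends continuously on $(\tau,1/q)$, in $C^\infty(\overline S)$.

For $q=\infty$ it is spanned by $-\partial_z\Gamma_\tau\,e_M$, where
\[
\Gamma_\tau=\big(|x|^2+|y|^2+z^2/(1-\tau)\big)^{(2-n)/2}.
\]
Normalize $\Xi=\Xi_\tau$ so that it tends to this map as $q\to\infty$. Then $\int\eta\,\Xi^M>0$ for large $q$, and
\[
\Delta(q\Xi')=\frac{\tau q}{|P|^2}\nabla_x\big(\dv_x\Xi'+q\partial_z\Xi^M\big)\to-\tau\nabla_x\partial_{zz}\Gamma_\tau=\Delta\nabla_x(\Gamma_0-\Gamma_\tau).
\]
The Dirichlet Laplacian is invertible on $(1-n)$-homogeneous functions that are odd in $x$. Hence $q\Xi'\to\nabla_x(\Gamma_0-\Gamma_\tau)$.

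By homogeneity, $J=-5\int_\Sigma\Xi\cdot X$. Projecting $\Sigma$ onto the cylinder $\{|x|=1\}$ gives
\[
-\frac{q^2}5J=\int_{|x|=1}\int_0^\infty\Big(1+\frac{z^2}{q^2}\Big)^{3/2}\big(q\Xi'\cdot x+z\Xi^M\big)\,dz .
\]
The integrand tends to $(2-n)\Gamma_0-z\partial_z\Gamma_0+(n-2)\Gamma_\tau$. By dominated convergence, the integral tends to a positive multiple of $(n-2)\sqrt{1-\tau}-(n-3)$. This number is positive for $\tau=0$, and negative for $\tau=\frac1{20}$ since $n\ge45$.
\end{proof}

We fix such a $q$. Choose a smooth $k:\R\to[-1,1]$, locally constant outside $[-1,1]$, with $0\le k'\le1$, $k(0)=0$, $k'(0)=1$. Define
\[
\gamma(s)=\exp\big(-\tau k(\log(s/|P|))\big),\qquad \bB(Q)=\gamma(|Q|)Q .
\]
Then $D^2\bB$ is bounded, and
\begin{equation}\label{B}
\bB(P)=P,\quad D\bB(P)=\mathbb A,\quad 0.9\le\gamma\le1.06,\quad 0.9\,I\le D\bB\le1.06\,I.
\end{equation}

\section{A radial profile}\label{sec:profile}

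In this section we build the cross-section of the cone. A dot stands for $t\frac d{dt}$, and functions of $t$ are also regarded as radial functions on $\R^5$. To a function $\beta(t)\in[0,1)$ that is a multiple of $t^{-5}$ for large $t$ we associate $b=1-\beta$ and
\begin{equation}\label{assoc}
\begin{gathered}
\dot\psi=(5\beta+\dot\beta)/b,\quad \psi(\infty)=0,\quad a_0=e^\psi,\\
f_\infty(t)=-\int_t^\infty s\beta(s)\,ds,\qquad H_0=Mf_\infty-tf_\infty'+\tfrac12(f_\infty')^2.
\end{gathered}
\end{equation}
Differentiation shows that
\begin{equation}\label{ids}
\dv(a_0\nabla f_\infty)=ta_0',\quad (t^5a_0b)'=5t^4a_0,\quad \dot H_0=t^2\big(\beta(M-2+\beta)-b\dot\beta\big).
\end{equation}

\subsection{Choice of the profile}
Let $\beta_*=1-\frac1{800M}$ and $m(\beta)=M+3-4\beta$. Let $\vartheta:(0,\infty)\to[0,1]$ equal $1$ on $(0,1]$ and $0$ on $[R,\infty)$. For $\mu\ge0$ consider
\begin{equation}\label{beta}
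\dot\beta=\beta\big(\theta\,b\,m(\beta)-5\big),\quad\beta(1)=\beta_*,\qquad\text{where }\ \theta=\frac{\vartheta t^2}{t^2b^2+\mu}.
\end{equation}
Along a solution,
\begin{equation}\label{along}
\dot\psi=\theta\beta m(\beta),\qquad \dot H_0=t^2(1-\theta b^2)\beta m(\beta).
\end{equation}
For an even integer $l\ge0$, with $\Lambda=l(l+M-2)$, we shall need to solve
\begin{equation}\label{ode}
\dot U=A-(3+\dot\psi)U,\quad \dot\omega=-5bA+(\Lambda-5M)U,\quad A=\theta(\omega-\phi-MbU),
\end{equation}
where $\phi$ is given. For $t\ge R$ one has $A=0$ and $U=U(R)(R/t)^3$, so that
\[
\omega(\infty)=\omega(R)+\tfrac13(\Lambda-5M)U(R).
\]

Let $\mu=0$ and $\phi=0$. Then $\beta=O(t^{M-2})$ as $t\to0$, and the matrix of \eqref{ode} tends at this rate to
\begin{equation}\label{matrix}
\begin{pmatrix}2-n&1\\ \Lambda&-5\end{pmatrix}.
\end{equation}
Its eigenvalues are $l-5$ and $2-n-l$, with eigenvectors $v_+=(1,l+M-2)$ and $v_-=(1,-l)$. Hence there is a non-zero solution of size $O(t^{l-5})$, unique up to a factor. We call $\vartheta$ \emph{$l$-nondegenerate} if $\omega(\infty)\ne0$ for this solution.

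\begin{lemma}\label{choice}
There exist $R$, with $100M\le R^2\le400M$, and $a_*>0$ with the following property. For every $L$ there is a smooth $\vartheta$ which is $l$-nondegenerate for $2\le l\le L$, and for which the solution to \eqref{beta} with $\mu=0$ satisfies $0<\beta<1$ and
\begin{equation}\label{thin}
\int_0^Rtb\,dt<1,\qquad a_0(0)>2a_*.
\end{equation}
\end{lemma}

\begin{proof}
First let $\vartheta=5(1-\beta_*)/m(\beta_*)$ on $(1,R)$, so that $\beta=\beta_*$ there. For $t\le1$ we have $\theta=b^{-2}$ and $\dot\beta=\beta(M-2+\beta)/b$. Substitution shows that the solution of size $O(t^{l-5})$ is given there by
\[
\dot U=\Big(1+\frac{l-6}b\Big)U,\quad U(1)=1,\qquad \omega=\big(M-1+(l-1)b\big)U .
\]
On $(1,R)$ the coefficients of \eqref{ode} are constant, so $\omega(\infty)$ is an entire function of $\log R$. Its value for $R=1$ is
\[
\tfrac13(l-2)(l+M+3)-(l-1)\beta_*,
\]
which is negative for $l=2$ and positive for $l\ge4$. Thus $\omega(\infty)\ne0$ for every even $l\ge2$, unless $R$ lies in a countable set. Fix $R$ outside this set and in the stated range. Then $\int_0^Rtb\,dt\le\frac34$. Put $a_*=a_0(0)/3$.

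Now replace $\vartheta$ by a smooth function close to it in $L^1(1,R)$. The finitely many required conditions persist, by continuous dependence.
\end{proof}

The number $L$ will be chosen in Section \ref{sec:apriori}, in terms of $M$, $q$ and $a_*$ only. After $L$ and $\vartheta$ we shall fix $0<\lambda_1<\lambda_2$. Finally $\mu>0$ will be small, and
\begin{equation}\label{eps}
\eps=\lambda\mu^{(M-2)/2},\qquad\lambda\in[\lambda_1,\lambda_2].
\end{equation}
Constants $c,C$, and the symbols $O$, $o$, $\approx$, refer to $\mu\to0$ and are uniform in $\lambda$ and $\tau$. We write $O^*(E)$ for a quantity bounded by $C\mu^{-j}E$, where \emph{$j$ is an absolute constant, independent of $M$ and $L$}. This notation is used finitely many times. We may therefore fix $M$ at the outset so large that every term $O^*(\eps^{1/10})$ below tends to $0$.

\subsection{The constitutive law}
Let $\tilde\beta$ solve \eqref{beta} with small $\mu>0$. It converges locally smoothly to the solution for $\mu=0$. For $t\le1$, as long as $\tilde\beta\le\frac12$, we have $\dot{\tilde\beta}/\tilde\beta=M-2+O(\tilde\beta+\mu t^{-2})$. Integrating backwards gives $\tilde\beta\approx t^{M-2}$ on $[\sqrt\mu,1]$, and all dot-derivatives of $\tilde\beta$ are $O(\tilde\beta)$ there.

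Fix a smooth non-increasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. From now on
\[
\beta=\big(1-\chi(t/\sqrt\mu)\big)\tilde\beta,
\]
and $b,\psi,a_0,f_\infty,H_0,\theta$ are associated with this $\beta$. Then $\psi'\ge0$, the inequalities \eqref{thin} hold, and $\psi$ is bounded in $C^6(\R^5)$. Both $\psi$ and $f_\infty$ are constant near $0$.

For $t\ge2\sqrt\mu$, equation \eqref{along} gives $\dot H_0>0$ and
\[
\dot\psi/\dot H_0=\vartheta\big/\big(\mu+(1-\vartheta)t^2b^2\big).
\]
In particular $H_0-\mu\psi$ equals a constant $c_\mu$ on $[2\sqrt\mu,1]$. Set $e_0=H_0-\mu\psi-c_\mu$ for $t\le1$, and $e_0=0$ for $t>1$. By \eqref{assoc} and \eqref{ids}, $e_0'$ is supported in $[\sqrt\mu,2\sqrt\mu]$, and there
\begin{equation}\label{leak}
e_0'=\mu^{-1/2}(t^2+\mu)\,\tilde\beta\,\chi'(t/\sqrt\mu)+O(\mu^{M-3/2}).
\end{equation}
Hence $e_0=O(\mu^{M/2})$. Since $\dot H_0\ge c\mu$ on $[1,R]$, there is a smooth function $G:\R\to[a_*,1]$, constant near $-\infty$, such that
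\begin{equation}\label{G}
\begin{gathered}
a_0=G(H_0-e_0),\qquad G=1\ \text{on }[H_0(R),\infty),\\
0\le G'\le\mu^{-1},\qquad |G''|+|G'''|\le C\mu^{-5}.
\end{gathered}
\end{equation}
To the left of the range of $H_0-e_0$ we simply let $(\log G)'$ pass from $1/\mu$ to $0$ on an interval of length $\mu/2$. The function $d=G'(H_0-e_0)$ vanishes for $t\ge R$, and
\begin{equation}\label{d}
d=\frac{a_0}\mu\ \text{ for }t\le1,\qquad |d|+|\dot d|\le C\mu^{-2},\qquad \theta=\frac{t^2d}{a_0+t^2b^2d}.
\end{equation}

\subsection{Solvability of the linear system}

\begin{proposition}\label{solve}
Let $l\le L$ be even and $|\phi|\le1$. There is a constant $c_l$, equal to $0$ if $l\ge2$, such that \eqref{ode} with datum $\phi-c_l$ has a solution satisfying
\[
\omega(\infty)=0,\qquad |U|+|A|=O^*\big(\min\{t^2,t^{-3}\}\big).
\]
\end{proposition}

\begin{proof}
Fix a large $T$, and let $I_1=(0,T\sqrt\mu]$, $I_2=[T\sqrt\mu,1/T]$. On $[1/T,R]$ the coefficients are uniformly bounded. On $I_2$ the matrix of \eqref{ode} differs from \eqref{matrix} by $O(\mu t^{-2}+t^{M-2})$, whose integral against $dt/t$ is $O(T^{-2})$. Levinson's contraction argument \cite[Chapter 3]{CL} yields homogeneous solutions
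\[
\mathbf y_+=t^{l-5}\big(v_++O(T^{-2})\big),\qquad \mathbf y_-=t^{2-n-l}\big(v_-+O(T^{-2})\big)\qquad\text{on }I_2.
\]
On $I_1$ we have $\theta=O(t^2/\mu)$. Writing $U=t^{-3}a_0^{-1}\int_0^ts^2a_0A\,ds$ turns \eqref{ode} into a Volterra system in the variable $t/\sqrt\mu$. For each value $\omega(0)$ it has a solution with
\[
|\omega|+\mu t^{-2}|U|\le C\big(|\omega(0)|+\|\phi\|_\infty\big).
\]

Let $l=0$. Both exponents are negative, so the solution with $\omega(0)=0$ stays bounded. Subtract $c_0=\omega(\infty)$ from both $\omega$ and $\phi$.

Let $l\ge2$, and let $\mathbf y$ be the homogeneous solution with $\omega(0)=1$. On $I_1$ it converges, after rescaling, to the solution for $\beta=0$. For the latter, $U$ and $\Omega=\omega-5\mu t^{-2}U$ satisfy
\[
\dot U=(2-n\theta)U+\theta\Omega,\qquad \dot\Omega=\Lambda U-5\Omega .
\]
Near $0$, $U$ is positive and $\Omega$ is bounded. It follows that $U$ and $\Omega$ are positive throughout. Thus $\mathbf y(T\sqrt\mu)$ lies in the positive quadrant, and is uniformly transversal to $\mathbf y_-$.

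Normalize $\mathbf y$ so that its $\mathbf y_+$-coefficient is $1$. Then $|\mathbf y|\le C(t+\sqrt\mu)^{l-5}\le C\mu^{-3/2}$ for $t\le R$. Every limit of $\mathbf y$ as $\mu\to0$ is a non-zero solution of size $O(t^{l-5})$. By Lemma \ref{choice}, the value $\omega(\infty)$ of $\mathbf y$ is bounded away from $0$.

For the datum $\phi$, take on $I_1$ the solution with $\omega(0)=0$. On $I_2$ use variation of constants, integrating the $\mathbf y_-$-component from the left and the $\mathbf y_+$-component from the right. The result is $O(\mu^{-3/2})$. By transversality, the mismatch at $T\sqrt\mu$ is removed by adding a multiple of $\mathbf y$ on $I_1$ and a multiple of $\mathbf y_-$ on $I_2$, both of size $O(\mu^{-3/2})$. Continue the solution to infinity, and subtract the multiple of $\mathbf y$ that makes $\omega(\infty)=0$. This multiple has size $O(\mu^{-3})$.
\end{proof}

\section{An approximate solution}

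\subsection{The boundary layer}
On $\R^5\times(0,\infty)$, with variables $t$ and $\xi$, let $\mathcal L=\Delta+\psi'\partial_t$. Since $\psi'\ge0$, both $-f_\infty$ and $(t^2+(1+\xi)^2)^{-3/2}$ are supersolutions. Hence there is a decaying solution to $\mathcal L\tilde f=0$ with $\tilde f(t,0)=-f_\infty(t)$ and $0\le\tilde f\le-f_\infty$. The function $f=f_\infty+\tilde f$ satisfies
\begin{equation}\label{f}
\dv(a_0\nabla f)=ta_0',\qquad f(t,0)=0,\qquad f_\infty\le f\le0 .
\end{equation}
Define
\[
W(t,\xi)=-\int_0^\xi\Big(M\tilde f-t\tilde f_t+\tfrac12|\nabla f|^2-\tfrac12(f_\infty')^2\Big),\qquad W_\infty(t)=W(t,\infty).
\]
By the barrier and local Schauder estimates, for $j\le4$ and $i\le3$,
\begin{equation}\label{decay}
\begin{gathered}
|\nabla^j\tilde f|\le C(1+t+\xi)^{-3}(1+t)^{-j},\\
|\nabla^i(W-W_\infty)|\le C(1+t+\xi)^{-2}(1+t)^{-i}.
\end{gathered}
\end{equation}
Taking $\xi=0$ gives the corresponding bounds for $W_\infty$. The following sign is the reason for the long interval with $\beta\approx1$ in our profile.

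\begin{proposition}\label{sink}
One has $\Delta W_\infty(0)\le-1$.
\end{proposition}

\begin{proof}
Near the axis $t=0$, the function $f$ is harmonic and $f_\infty$ is constant. Let $\Delta'$ be the Laplacian in $\R^5$. On the axis,
\[
\Delta'(M\tilde f-t\tilde f_t)=-(M-2)f_{\xi\xi},\qquad \tfrac12\Delta'|\nabla f|^2=|\nabla^2f|^2-(f_\xi f_{\xi\xi})_\xi ,
\]
and $f_{\xi\xi}(0,0)=0$. Therefore, with $D=-f_\xi(0,0)$,
\begin{equation}\label{Q}
-\Delta W_\infty(0)=\int_0^\infty|\nabla^2f(0,\xi)|^2d\xi-(M-2)D .
\end{equation}

Let $v(t)$ be the regular radial solution to $\mathcal Lv=v$ with $v(R)=1$. It is positive and increasing. By \eqref{ids},
\[
t^4a_0v'=\int_0^ts^4a_0v\,ds\le\tfrac15t^5a_0b\,v,
\]
so $v(0)\ge e^{-1/5}$ by \eqref{thin}. The function $-f+\frac12t^2+\frac52\xi(\pi-\xi)$ is annihilated by $\mathcal L$. It dominates $\frac12R^2v\sin\xi$ on the boundary of $\{t<R,\ 0<\xi<\pi\}$, hence inside. Thus
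\[
D\ge\tfrac12e^{-1/5}R^2-\tfrac52\pi\ge R^2/3.
\]

On the other hand, $|f|\le\int_0^\infty t\beta\,dt\le R^2$. Taylor's formula for $f(0,\cdot)$ at $\xi_0=2R^2/D$ gives $R^2\le(\xi_0^3/3)^{1/2}\|f_{\xi\xi}(0,\cdot)\|_{L^2}$. So the integral in \eqref{Q} is at least $3D^3/(8R^2)\ge DR^2/24\ge4MD$.
\end{proof}

\subsection{Change of coordinates}
On $\R^n_+$ set
\[
Y=\frac y\eps,\quad s=|Y|,\quad t=\frac sr,\quad \xi=\frac z{\eps r},\quad \De=\eps\nabla=(\eps\nabla_x,\nabla_Y,\eps\partial_z).
\]
Pointwise formulas for homogeneous functions are always written on $\{r=1\}$. For a $(-n)$-homogeneous function $v$ put
\[
\oint v=\int_\Sigma\int_{\R^5}v\,dY\,d\Sigma=\frac1{q\eps^5}\int_Sv .
\]
One can integrate by parts in $\oint$, with boundary terms only on $\{Z=0\}$.

Let $\varrho$ be a smooth positive $1$-homogeneous function of $(r,|y|)$, equal to $r$ if $|y|\le r$ and to $|y|$ if $|y|\ge2r$. For $v$ homogeneous of degree $j$, let $\|v\|_1=\oint|v|\varrho^{-n-j}$ and $\|v\|^2=\oint|v|^2\varrho^{-n-2j}$. The Poincar\'e and Hardy inequalities on $S$ give
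\begin{equation}\label{hardy}
\eps\|v\|+\|v/(1+t)\|\le C(M,q)\|\De v\|\qquad\text{for }v\in\V_1\cup\V_{1-n}.
\end{equation}

If $u=(x,qz)+\eps^2w$, then
\[
|\nabla u|^2=|P|^2+2\eps^2H[w],\qquad H[w]=\dv_Xw+\tfrac12|\De w|^2 .
\]
We shall solve $\dv(\hat a(|\nabla u|)\nabla u)=0$ with $w\in\V_1$, where
\begin{equation}\label{ahat}
\hat a(\rho)=G\Big(\frac{\rho^2-|P|^2}{2\eps^2}\Big)\gamma(\rho).
\end{equation}
This function is smooth, is constant near $0$ and near $\infty$, and satisfies $(\rho\hat a)'\ge0.9a_*$.

With $\chi_\eps=\chi(\eps^{2/3}t)$, the approximate solution is $u_0=(x,qz)+\eps^2w_0$, where
\[
w_0=\chi_\eps\Big(f(t,\xi)X+\frac\eps qrW(t,\xi)e_M\Big)\in\V_1 .
\]
We also set $w_1=\frac\eps qrW_\infty(t)e_M$, $\gamma_0=\gamma(|\nabla u_0|)$, and
\[
\ell(v)=\nabla u_0\cdot\nabla v=\dv_Xv+\De w_0\cdot\De v,\qquad \ell_0(v)=\dv_Xv+t\beta X\cdot\partial_sv .
\]

\subsection{The errors}
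Write $\nabla f=(0,\nabla_Yf,f_\xi)$. Since $\nabla_Xt=-tX$ and $\nabla_X\xi=\frac q\eps e_M-\xi X$, the bounds \eqref{decay} yield
\begin{equation}\label{Dw0}
\De w_0=\chi_\eps X\otimes\nabla f+O\big(\eps(1+t)^{-3}+t^{-4}\mathbf 1_{\{t\ge\eps^{-2/3}\}}\big).
\end{equation}
The remainder is $O(\eps)$ both uniformly and in the norm $\|\cdot\|$. Moreover,
\[
\dv_X(fX)=Mf-tf_t,\qquad \dv_X\Big(\frac\eps qrWe_M\Big)=W_\xi+\frac\eps qZ(W-tW_t-\xi W_\xi).
\]
By the definition of $W$, it follows that $H[w_0]=H_0+O(\eps)$. Also $H[w_0]=O((1+t)^{-3})$, whence $\gamma_0=1+O(\eps^2(1+t)^{-3})$.

For $t\le2R$, each term of order $\eps$ in $H[w_0]$ carries the factor $Z=\eps\xi/q$. By \eqref{decay}, its coefficient can be replaced by its limit as $\xi\to\infty$ at the cost $O(\eps^2)$. Define
\begin{equation}\label{e}
e=H[w_0]-(H_0-e_0)=e_0+\ell_0(w_1)+O(\eps^2)\qquad\text{for }t\le2R,
\end{equation}
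and $e=0$ for $t>2R$. Then $e=O(\eps)$. The function $\bar H=H[w_0]-e$ satisfies
\begin{equation}\label{Hbar}
G(\bar H)=a_0,\quad G'(\bar H)=d,\qquad \bar H\ge H_0(R)+c\ \text{ for }t>2R.
\end{equation}

Finally, let $\mathcal R(\zeta)=\oint a_0\gamma_0\ell(\zeta)$. Extend $\mathbf V=\chi_\eps a_0X\otimes\nabla f$ with degree $0$. By \eqref{f},
\begin{equation}\label{res0}
\nabla_Xa_0+\eps\dv\mathbf V=O\big(\eps(1+t+\xi)^{-2}(1+t)^{-2}+t^{-5}\mathbf 1_{\{t\ge\eps^{-2/3}\}}\big).
\end{equation}
Together with \eqref{hardy}, \eqref{Dw0} and the bound for $\gamma_0$, this gives
\begin{equation}\label{res}
|\mathcal R(\zeta)|\le C\eps\|\De\zeta\|\qquad\text{for }\zeta\in\V_{1-n}.
\end{equation}

\section{An a priori estimate}\label{sec:apriori}

For $\varphi\in\V_1$ and $\nu\in[0,1]$ set $u=u_0+\eps^2\varphi$ and
\begin{align*}
h&=H[w_0+\varphi]-\bar H=e+\ell(\varphi)+\tfrac12|\De\varphi|^2,\qquad a_1=G(\bar H+h),\\
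\alpha&=\nu(a_1-a_0)+(1-\nu)d\,\ell(\varphi),\\
\bC&=\nu a_1\eps^{-1}\big(\bB(\nabla u)-\bB(\nabla u_0)\big)+(1-\nu)a_0\mathbb A\De\varphi,\\
\mathcal D&=\nu(a_1-a_0)h+(1-\nu)d\,\ell(\varphi)^2\ge0,\qquad \E^2=\|\De\varphi\|^2+\|\mathcal D\|_1 .
\end{align*}
For a $(1-n)$-homogeneous map $\zeta$ write $\hat\zeta=\chi_\eps(1-\chi(\xi))\zeta$. Define
\[
\Gamma_*=(r^2+s^2/\mu)^{(2-n)/2},\qquad \zeta_*=\nabla_X\Gamma_*,
\]
\[
\Psi_1(\zeta)=\|\hat\zeta_*\|^{-2}\oint\zeta\cdot\hat\zeta_*,\qquad \Psi_2(\zeta)=\eps^{-3/2}\int_S\eta\,\zeta^M .
\]
Since $\|\hat\zeta_*\|^2\approx\mu^{5/2}$, inequality \eqref{hardy} gives $\Psi_1(\zeta)=O^*(\|\De\zeta\|)$ and $\Psi_2(\zeta)=O(\|\De\zeta\|)$. We look for $(\varphi,\kappa)\in\V_1\times\R^2$ such that, for all $\zeta\in\V_{1-n}$,
\begin{gather}
\oint\big(\alpha\gamma_0\ell(\zeta)+\bC\cdot\De\zeta\big)+\nu\mathcal R(\zeta)=\kappa_1\Psi_1(\zeta)+\kappa_2\Psi_2(\zeta),\label{P}\\
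\oint d\,\ell_0(\varphi)=0,\qquad\int_S\eta\,\varphi^M=0 .\label{N}
\end{gather}
For $\nu=0$ this problem is linear and homogeneous. For $\nu=1$ the left-hand side of \eqref{P} equals $\oint\hat a(|\nabla u|)\nabla u\cdot\nabla\zeta$.

\begin{proposition}\label{apriori}
Let $\delta=\eps^{9/10}$. One can choose $L$, $\lambda_1$ and $\lambda_2$ so that the following holds for small $\mu$. Every solution to \eqref{P}--\eqref{N} with $\E\le\delta$ satisfies $\E\le\delta/2$ and $|\kappa|\le\frac12$. If moreover $\nu=1$, then
\begin{equation}\label{signs}
\begin{aligned}
&\kappa_1>0\ \text{ if }\lambda=\lambda_1,&\qquad&\kappa_1<0\ \text{ if }\lambda=\lambda_2,\\
&\kappa_2>0\ \text{ if }\tau=0,&&\kappa_2<0\ \text{ if }\tau=\tfrac1{20}.
\end{aligned}
\end{equation}
\end{proposition}

In the rest of this section $(\varphi,\kappa)$ is a solution with $\E\le\delta$, and all estimates are uniform in $\nu$. The proof uses three lemmas. The first one linearizes $\alpha$.

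\begin{lemma}\label{lin}
One has $\alpha^2\le\mathcal D/\mu$ and $\nu(a_1-a_0)^2\le\mathcal D/\mu$. For $t>2R$, $|\alpha|\le C\mathcal D$. Moreover,
\begin{equation}\label{rem}
\big\|\alpha-d(\ell_0(\varphi)+\nu e)\big\|_1=O^*(\eps^{11/10}).
\end{equation}
\end{lemma}

\begin{proof}
The pointwise bounds follow from \eqref{G} and \eqref{Hbar}. They settle \eqref{rem} on $\{t>2R\}$.

Let $\sigma=\eps^{3/5}$. If $|h|\le\sigma$, then $a_1-a_0-dh=O^*(\sigma^2)$. Suppose $|h|>\sigma$. By Glaeser's inequality, $\sqrt{G'}$ has Lipschitz constant at most $\|G'''\|_\infty^{1/2}$. Hence $d\le2G'(\bar H+h')+O^*(\sigma^2)$ for $|h'|\le\sigma$. Averaging over $h'$ between $0$ and $\sigma\,{\rm sgn}\,h$ gives $d\le2|a_1-a_0|/\sigma+O^*(\sigma^2)$. In both cases
\[
|a_1-a_0-dh|\le3\sigma^{-1}(a_1-a_0)h+O^*\big(\sigma^2(1+|h|)\big).
\]
The integral of $|h|$ over $\{t\le2R\}$ is $O(\delta/\eps)$. So on this set $\nu|a_1-a_0-dh|$ has integral $O^*(\delta^2/\sigma+\sigma^2\delta/\eps)=O^*(\eps^{11/10})$.

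The remaining terms are $\frac\nu2d|\De\varphi|^2$ and $d(\ell(\varphi)-\ell_0(\varphi))$. The first has integral $O^*(\delta^2)$. By \eqref{decay} and \eqref{Dw0},
\begin{equation}\label{ll0}
|\ell(v)-\ell_0(v)|\le C\big(\eps+(1+\xi)^{-3}\big)|\De v|\qquad\text{for }t\le2R,
\end{equation}
and the factor in brackets has $L^2$ norm $O(\eps^{1/2})$ there. So the second has integral $O^*(\eps^{1/2}\delta)$.
\end{proof}

We call $\zeta$ \emph{$K$-regular} if it is equivariant, $(1-n)$-homogeneous and locally Lipschitz for $r>0$, if $\zeta^M=0$ on $\{Z=0\}$, and if
\[
|\zeta|+|\nabla_X\zeta|+(1+t)|\nabla_Y\zeta|\le K(1+t)^{-3}.
\]
On such maps, \eqref{P} reduces to the limit form
\[
\B(v,\zeta)=\oint\big(a_0\nabla_Yv\cdot\nabla_Y\zeta+d\,\ell_0(v)\ell_0(\zeta)\big).
\]

\begin{lemma}\label{test}
If $\zeta$ is $K$-regular, then
\begin{equation}\label{T}
\kappa_1\Psi_1(\hat\zeta)=\B(\chi_\eps\varphi,\zeta)+\nu\Big(\mathcal R(\hat\zeta)+\oint d\,e\,\ell_0(\zeta)\Big)+O^*(K\eps^{11/10}).
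\end{equation}
The expression in brackets is $O^*(K\eps)$, and $\Psi_1(\hat\zeta)=O^*(K)$.
\end{lemma}

\begin{proof}
Test \eqref{P} with $\hat\zeta\in\V_{1-n}$, and note that $\Psi_2(\hat\zeta)=0$. Since $|\zeta^M|\le CKZ$, both $\ell(\hat\zeta)$ and $\De\hat\zeta$ are $O(K)$. As in \eqref{ll0}, $\gamma_0\ell(\hat\zeta)-\ell_0(\zeta)$ has $L^2$ norm $O(K\eps^{1/2})$ on $\{t\le2R\}$. Lemma \ref{lin} then gives
\[
\oint\alpha\gamma_0\ell(\hat\zeta)=\oint d\big(\ell_0(\varphi)+\nu e\big)\ell_0(\zeta)+O^*(K\eps^{11/10}).
\]

Next, $|\bC|\le2|\De\varphi|$ and $\|\De\hat\zeta-(0,\nabla_Y(\chi_\eps\zeta),0)\|\le CK\eps^{1/2}$. The $Y$-columns of $P$ vanish, so the $Y$-columns of $\bC$ equal
\[
a_0\nabla_Y\varphi+O\big(\eps|\De\varphi|+|\De\varphi|^2+\nu(a_1-a_0)^2\big).
\]
Hence $\oint\bC\cdot\De\hat\zeta=\oint a_0\nabla_Y\varphi\cdot\nabla_Y(\chi_\eps\zeta)+O^*(K\eps^{1/2}\delta)$. By \eqref{hardy}, moving $\chi_\eps$ from $\zeta$ to $\varphi$ costs $O(K\eps\delta)$. This proves \eqref{T}. The last assertions follow from \eqref{res}, from $\|\De\hat\zeta\|\le CK$, and from $e=O(\eps)$.
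\end{proof}

Let $\Phi_l$, $l=0,2,4,\dots$, be the spherical harmonics of degree $l$ that depend only on $Z$, normalized in $L^2(\Sigma)$. They form an orthonormal basis of the functions of $Z$ in $L^2(\Sigma)$. They satisfy $\Delta_\Sigma\Phi_l=-\Lambda\Phi_l$, and $\nabla_\Sigma\Phi_l=0$ on $\partial\Sigma$.

\begin{lemma}\label{dual}
Let $l\le L$ and $|\phi(t)|\le1$. There is an $O^*(1)$-regular $\zeta$ such that
$\B(\chi_\eps\varphi,\zeta)=\oint d\,\ell_0(\varphi)\phi\,\Phi_l$.
\end{lemma}

\begin{proof}
Take $c_l,U,\omega,A$ from Proposition \ref{solve}. Set $\zeta=\zeta_1\Phi_lX+\zeta_2\nabla_\Sigma\Phi_l$, where $\dot\zeta_1=bA+MU$, $\dot\zeta_2=-U$, and $\zeta_i(\infty)=0$. This map is $O^*(1)$-regular. One has $-5\zeta_1-\Lambda\zeta_2=\omega$, whence $\ell_0(\zeta)=(\omega-b^2A-MbU)\Phi_l$. By \eqref{d},
\[
\sigma:=d\big(\ell_0(\zeta)-(\phi-c_l)\Phi_l\big)=t^{-2}a_0A\,\Phi_l .
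\]
Extend $\mathfrak m=t^{-1}a_0U\Phi_l$ with degree $1-n$. The equation for $U$ reads $s^{-4}\partial_s(s^4\mathfrak m)=\sigma$. Thus $\nabla_X\mathfrak m=-(M\mathfrak m+t\sigma)X+\nabla_\Sigma\mathfrak m$, and
\[
a_0\partial_s\zeta+t\beta\sigma X+\nabla_X\mathfrak m=0 .
\]
For $v=\chi_\eps\varphi$, two integrations by parts give $\oint\sigma\dv_Xv=\oint\partial_sv\cdot\nabla_X\mathfrak m$. Consequently
\[
\B(v,\zeta)-\oint d\,\ell_0(v)(\phi-c_l)\Phi_l=\oint\big(a_0\partial_sv\cdot\partial_s\zeta+\sigma\ell_0(v)\big)=0.
\]
The term containing $c_l$ vanishes by \eqref{N}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
\emph{Step 1: the multiplier $\kappa_1$.} The map $\zeta_*$ is $O^*(1)$-regular, and $\Psi_1(\hat\zeta_*)=1$. Let $\B_0$ be the form obtained from $\B$ by replacing $a_0$, $d$, $\beta$ with $a_0(0)$, $a_0(0)/\mu$, $0$. Since $\Delta_X\Gamma_*+\mu\Delta_Y\Gamma_*=0$, for $v=\chi_\eps\varphi$ and for $v=w_1$ we have
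\begin{equation}\label{green}
\B_0(v,\zeta_*)=-a_0(0)\oint\dv_X(v\,\Delta_Y\Gamma_*)=a_0(0)\int_{\partial\Sigma}\int_{\R^5}v^M\Delta_Y\Gamma_*\,dY .
\end{equation}
The differences between the coefficients of $\B$ and $\B_0$, and their dot-derivatives, are $O^*(\min\{t,1\}^{M-2})$. The derivatives of $\Gamma_*$ up to order three are $O^*((1+t^2/\mu)^{(2-n)/2})$. By \eqref{eps}, the products are $O^*(\eps(1+t)^{-5})$. Integrating by parts the term with $\dv_X(\chi_\eps\varphi)$, and using \eqref{hardy} and \eqref{green}, we find $\B(\chi_\eps\varphi,\zeta_*)=O^*(\eps\delta)$. Lemma \ref{test} yields
\begin{equation}\label{k1}
\kappa_1=O^*(\eps).
\end{equation}

Let $\nu=1$. We compute the bracket in \eqref{T} for $\zeta=\zeta_*$ up to $O^*(\eps^2)$. In $\mathcal R(\hat\zeta_*)$ we may replace $\gamma_0$ by $1$, and the terms in \eqref{res0} contribute $O^*(\eps^2)$. So do the $x$- and $z$-columns of the remainder in \eqref{Dw0}, since $\|\eps\nabla_X\hat\zeta_*\|_1=O^*(\eps)$. For $t\le\eps^{-2/3}$ its $Y$-columns are $\frac\eps qe_M\otimes\nabla_YW$. By \eqref{decay},
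\[
\mathcal R(\hat\zeta_*)=\oint a_0\nabla_Yw_1\cdot\nabla_Y\zeta_*+O^*(\eps^2).
\]
In view of \eqref{e}, the bracket equals $\B(w_1,\zeta_*)+\oint d\,e_0\,\ell_0(\zeta_*)+O^*(\eps^2)$. Freezing the coefficients again costs $O^*(\eps^2)$. By \eqref{green},
\[
\frac{\kappa_1}{a_0(0)}=|\Sigma|\int_{\R^5}e_0'\,\partial_s\Gamma_*\,dY+\frac\eps q|\partial\Sigma|\int_{\R^5}\Gamma_*\Delta W_\infty\,dY+O^*(\eps^{11/10}).
\]
By \eqref{leak}, the first integral is positive and $\approx\mu^{5/2}\mu^{(M-2)/2}$. Since $\Delta W_\infty$ is uniformly Lipschitz, the second equals $\mu^{5/2}(c\,\Delta W_\infty(0)+o(1))$ with $c>0$. Proposition \ref{sink} now gives
\[
\kappa_1=\mu^{5/2}\eps\,\big(c'/\lambda-c''+o(1)\big),
\]
where $c',c''$ lie between positive constants independent of $\mu$, $\lambda_1$ and $\lambda_2$. The first line of \eqref{signs} follows by taking $\lambda_1$ small and $\lambda_2$ large.

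\emph{Step 2: the region away from the cone.} We claim that
\begin{equation}\label{k2}
|\kappa_2|+\eps\|\varphi\|=o(\delta).
\end{equation}
Consider a sequence of solutions with $\mu\to0$ and $\tau$ convergent. The maps $\tilde\varphi=\eps^{-3/2}\delta^{-1}\varphi$ are bounded in $W^{1,2}_0(S)$, and we may assume that they converge weakly to some $\varphi_\infty$.

Let $\zeta\in\V_{1-n}$ be smooth and vanish near $\{y=0\}$. For small $\mu$ one has $a_0=1$ and $w_0=0$ on its support, so $\mathcal R(\zeta)=\Psi_1(\zeta)=0$. By Lemma \ref{lin}, the term with $\alpha$ in \eqref{P} is $O(\delta^2)$. On the same support $\bC=\mathbb C\,\De\varphi$, where $\mathbb C$ is bounded and tends to $\mathbb A$ in measure. Dividing \eqref{P} by $\eps^{-3/2}\delta$ gives
\[
q^{-1}\int_S\mathbb A\nabla\varphi_\infty\cdot\nabla\zeta=\frac{\kappa_2}\delta\int_S\eta\,\zeta^M+o(1).
\]
Hence $\kappa_2/\delta$ converges. The set $\{y=0\}$ has zero capacity, so the limit identity holds for all $\zeta\in\V_{1-n}$. Choosing $\zeta=\Xi_\tau$ shows that $\kappa_2/\delta\to0$. Then $\varphi_\infty$ is a multiple of $ze_M$, and it vanishes by \eqref{N}. Rellich's theorem gives \eqref{k2}. In particular $|\kappa|\le\frac12$.

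\emph{Step 3: the sign of $\kappa_2$.} Let $\nu=1$ and test \eqref{P} with $\Xi=\Xi_\tau$. By \eqref{B} and Proposition \ref{outer},
\[
\oint\bB(\nabla u)\cdot\nabla\Xi=O(\|\nabla u-P\|^2)=O(\eps^2).
\]
Moreover $\|a_1-a_0\|_1+\|a_1-a_0\|=O^*(\delta)$ and $\kappa_1\Psi_1(\Xi)=O^*(\eps)$. Therefore
\[
\kappa_2\Psi_2(\Xi)=\oint(a_1-1)\bB(\nabla u)\cdot\nabla\Xi+o(1)=-J(\tau)\int_{\R^5}(1-a_0)\,dY+o(1).
\]
The last integral is bounded below by a positive constant, and $\Psi_2(\Xi)>0$. Proposition \ref{outer} gives the second line of \eqref{signs}.

\emph{Step 4: the energy.} In this step $C_1$ denotes constants that depend only on $M$, $q$ and $a_*$. Test \eqref{P} with $\varrho^{-n}\varphi$. Since $\ell(\varphi)=h-e-\frac12|\De\varphi|^2$ and $a_1-a_0\le a_1$, the bounds \eqref{B} give
\[
\alpha\gamma_0\ell(\varphi)+\bC\cdot\De\varphi\ge0.9\,\mathcal D+\tfrac13a_*|\De\varphi|^2-2\nu|a_1-a_0||e| .
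\]
Let $\phi=\varphi\cdot\nabla_X\varrho^{-n}$. Apart from $\oint\alpha\phi$, the terms in which $\varrho$ is differentiated are $O(\delta\eps\|\varphi\|)+O^*(\eps\delta^2)$. Using \eqref{res}, \eqref{k1} and \eqref{k2}, we obtain
\begin{equation}\label{energy}
\E^2\le C_1\Big|\oint\alpha\phi\Big|+o(\delta^2).
\end{equation}
The function $\phi$ is supported in $\{t\le2/\eps\}$, and satisfies $\|\nabla_Y\phi\|\le C_1\delta$ and $\eps\|\phi\|=o(\delta)$. Expand it as $\phi=\sum_l\phi_l(t)\Phi_l$.

To treat $\phi_>=\sum_{l>L}\phi_l\Phi_l$, let
\[
\zeta=-\sum_{l>L}\frac{\phi_l\nabla_\Sigma\Phi_l}{l(l+M-2)}\in\V_{1-n}.
\]
Then $\dv_X\zeta=\phi_>$ and $X\cdot\zeta=0$. Since $\eps t\le2$ on the support,
\[
\|\De\zeta\|\le C_1\big(L^{-1}\|\nabla_Y\phi\|+\eps\|\phi\|\big)\le(C_1/L+o(1))\delta .
\]
By \eqref{Dw0} and $X\cdot\zeta=0$, one has $\gamma_0\ell(\zeta)=\phi_>+O(\eps|\De\zeta|+\eps|\zeta|/(1+t))$. Testing \eqref{P} with $\zeta$, and recalling that $|\bC|\le2|\De\varphi|$, we get
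\[
\Big|\oint\alpha\phi_>\Big|\le(C_1/L+o(1))\delta^2 .
\]

Now let $l\le L$. The function $\phi_l$ is radial and compactly supported in $\R^5$, so $|\phi_l(t)|\le C\delta t^{-3/2}$. Its $L^2$ norm on $\{t<\mu\}$ is $O(\mu\delta)$, while $\|\alpha\|\le\mu^{-1/2}\delta$. This region thus contributes $o(\delta^2)$. On $\{t\ge\mu\}$ one has $\phi_l=O^*(\delta)$. By \eqref{rem}, Lemmas \ref{dual} and \ref{test}, and \eqref{k1}, this region contributes $O^*(\eps\delta)=o(\delta^2)$.

Inequality \eqref{energy} becomes $\E^2\le(C_1/L+o(1))\delta^2$. It suffices to take $L\ge8C_1$, a choice that does not depend on $\vartheta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first treat the uniformly elliptic system defined by \eqref{ahat}.

\begin{proposition}\label{exist}
For small $\mu$ there exist $\lambda$, $\tau$ and a Lipschitz, equivariant, one-homogeneous weak solution $u$ to $\dv(\hat a(|\nabla u|)\nabla u)=0$ in $\R^{M+5}_+$, such that $u=(x,0)$ on $\{z=0\}$ and $u$ is not linear.
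\end{proposition}

\begin{proof}
Identify $\V_1$ and $\V_{1-n}$ by restriction to $S$. The left-hand side of \eqref{P} defines an operator $\mathcal N$ from $\V_1$ to its dual, continuous also in $(\nu,\lambda,\tau)$. It is generated by a field that is Lipschitz and strongly monotone in $\nabla\varphi$. For fixed $\mu$ and large $K$, the operator $\mathcal N+K$ is therefore strongly monotone, where $K$ acts through the scalar product of $L^2(S)$. Equation \eqref{P} reads
\[
\varphi=(\mathcal N+K)^{-1}(K\varphi+\kappa_1\Psi_1+\kappa_2\Psi_2),
\]
and the right-hand side is compact. So the Leray--Schauder degree is available.

Regard $(\varphi,\kappa,\lambda,\tau)$ as unknown in the bounded open set
\[
\big\{\E<\delta,\ |\kappa|<1,\ \lambda_1<\lambda<\lambda_2,\ 0<\tau<\tfrac1{20}\big\},
\]
and consider \eqref{P}--\eqref{N} with $\nu=1$, together with the equation $\kappa=0$. Let $(\bar\lambda,\bar\tau)$ be the center of the parameter rectangle. Deform the equation $\kappa=0$ linearly into $(\bar\lambda-\lambda,\bar\tau-\tau)=0$. Then decrease $\nu$ to $0$; the set varies with $\nu$, but $\E$ is jointly continuous. By Proposition \ref{apriori}, no solution meets the boundary during either homotopy.

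For $\nu=0$, problem \eqref{P}--\eqref{N} is linear and $\E$ is a norm. By Proposition \ref{apriori} and scaling, it has only the zero solution. The degree is thus $\pm1$, and there is a solution with $\nu=1$ and $\kappa=0$.

By \eqref{weak}, $u=u_0+\eps^2\varphi$ solves the system. Since $\|\nabla_Yw_0\|\ge c$ and $\|\nabla_Y\varphi\|\le\delta$, the map $u$ depends on $y$. An equivariant linear map does not, so $u$ is not linear.

It remains to prove Lipschitz continuity. As in \cite{CE,Fo}, it comes from the linearity of the system for large gradients. By difference quotients, the odd extension of $v=u-(x,0)$ belongs to $W^{2,2}_{\rm loc}(\R^{M+5})$. For some $K'$ one has $\Delta v=0$ a.e.\ on $\{|\nabla v|>K'\}$. Let $\Theta\ge0$ be a smooth convex function of linear growth, with bounded first and second derivatives, that vanishes for $|Q|\le K'$. In the identity
\[
\sum_j\int\nabla\partial_jv\cdot\nabla\zeta_j=\sum_j\int\Delta v\cdot\partial_j\zeta_j
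\]
take for $\zeta$ the product of $D\Theta(\nabla v)$ with a nonnegative test function. The right-hand side vanishes. So $\Theta(\nabla v)$ is subharmonic, hence locally bounded. Since $\nabla v$ is $0$-homogeneous, it is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be as in Proposition \ref{exist}. Add a tangential variable $x_0$ and set $\tilde u=(x_0,u)$. Then $|\nabla\tilde u|^2=1+|\nabla u|^2$, so $|\nabla\tilde u|$ takes values in a compact interval $[1,K]$. The map $\tilde u$ solves the system with $a(\sqrt{1+\rho^2})=\hat a(\rho)$. This $a$ is smooth on $[1,K]$, because $\hat a$ is constant near $0$.

The quantity $\rho\hat a'/\hat a$ is at least $-\frac1{20}$, and is nonnegative for $\rho\le1$. Hence $(sa(s))'\ge0.9\,a(s)>0$ on $[1,K]$. Extend $sa(s)$ to a smooth function on $(0,\infty)$, with positive derivative, that equals $s^{p-1}$ near $0$ and near $\infty$. This does not affect $\tilde u$.

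The theorem follows with $n_0=M+6$. Larger $n$ and $N$ are reached by adding variables on which $\tilde u$ does not depend, and components equal to zero.
\end{proof}

\section{Proof of Theorem \ref{global}}

We use two standard facts on Lipschitz solutions to a smooth, uniformly elliptic autonomous system with linear data on a flat boundary. First, by the $W^{2,2}$ estimate, blow-ups at a boundary point converge along a subsequence, strongly in $W^{1,2}_{\rm loc}$, to a solution in the half-space. Second, there is a threshold, depending only on the system and on the Lipschitz constant, with the following property. If the mean square oscillation of the gradient on some half-ball is below the threshold, then the solution is smooth near the center of that half-ball (see \cite{GNJS,Gr}). Hence a boundary point is regular whenever one blow-up at that point is regular at the origin.

\begin{proof}[Proof of Theorem \ref{global}]
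Take $a=\hat a$ and $u$ from Proposition \ref{exist}. By Uhlenbeck's theorem \cite{Uh} and linear theory, $u$ is smooth in the open half-space. The origin is singular. Let $(x_0,y_0,0)\ne0$, and let $(x,0)+v$ be a blow-up of $u$ at this point. By equivariance and homogeneity, and since $|u-(x,0)|\le Cz$, the map $v$ is constant in the directions tangent to the orbit of the point under rotations and dilations.

If $x_0\ne0$ and $y_0\ne0$, then $v$ depends on two variables only. The $W^{2,2}$ estimate and the Poincar\'e inequality in the plane show that the mean square oscillation of $\nabla v$ at the origin tends to zero. So the point is regular.

If $y_0=0$, then $v$ does not depend on $x$. It solves the system with coefficient $\hat a(\sqrt{M-1+|\nabla v|^2})$ and has zero boundary values. By odd reflection and \cite{Uh} it is smooth, and the point is regular.

If $x_0=0$ and the point is singular, replace $u$ by this blow-up. It does not depend on $y$, so it is an $O(M-1)$-equivariant Lipschitz solution in $\R^M_+$, singular at the origin. Its blow-ups at the other boundary points depend on two variables, up to the linear datum. Those points are therefore regular.

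In either case we have a solution in a half-space that is singular at the origin and smooth elsewhere up to the boundary. Let $\Omega$ be a smooth bounded convex subset of this half-space containing the unit half-ball, and let $g=u|_{\partial\Omega}$. Then $g$ is smooth, because it is linear near the origin. By strict convexity, $u$ is the only weak solution to \eqref{sys}. If the bounded function $\nabla u$ belonged to ${\rm VMO}(\Omega)$, the origin would be regular.
\end{proof}

\end{document}
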